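\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\bc}{\mathbf c}
\newcommand{\ff}{\varphi}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Rearrangements of general orthonormal systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G(N)$ be the least number such that any $N$ orthonormal functions can be arranged so that the maximal partial sum operator has $L_2$ norm at most $G(N)$. The Menshov--Rademacher theorem gives $G(N)\ll\log N$, and for uniformly bounded systems Bourgain obtained the bound $\log\log N$. We prove that
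$$(\log N)^{1/10}\ll G(N)\ll(\log N)^{1/2}\log\log N.$$
Thus a rearrangement improves the Menshov--Rademacher bound for every orthonormal system, while Bourgain's theorem is false without uniform boundedness. The upper bound uses entropy estimates obtained from greedy approximation in smooth Banach spaces. The lower bound uses Walsh wave packets and concentration of measure.
\end{abstract}

{\it MSC classification:} Primary 42C15; Secondary 42C20, 41A46, 46B09.

\section{Introduction}\label{I}

Convergence of an orthogonal series in $L_2$ does not depend on the order of its terms, but convergence almost everywhere does. Kolmogorov asked whether every orthonormal system can be ordered so that all series with square summable coefficients converge almost everywhere (see \cite{KS,O}). This paper is concerned with the finite, quantitative form of that question.

Let $\Phi=\{\ff_j\}_{j=1}^N$ be a real orthonormal system on a probability space $(\Omega,\mu)$. For a permutation $\tau$ of $\{1,\dots,N\}$ put
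$$
M(\Phi,\tau):=\sup_{\sum a_j^2\le1}\Bigl\|\max_{n\le N}\Bigl|\sum_{j=1}^n a_j\ff_{\tau(j)}\Bigr|\Bigr\|_2,
\qquad G(N):=\sup_\Phi\min_\tau M(\Phi,\tau).
$$
Note that one permutation has to serve all coefficient vectors. Garsia \cite{G} conjectured that $G(N)$ is bounded. We recall the two basic upper bounds. The first is the Menshov--Rademacher theorem.

\begin{Theorem}\textnormal{(see \cite{KS})}\label{MR}
For all $\Phi$ and $\tau$ we have $M(\Phi,\tau)\le C\log(2N)$.
\end{Theorem}

\begin{Theorem}\textnormal{\cite{B1}}\label{Bo}
If $N\ge16$ and $\|\ff_j\|_\infty\le A$ for all $j$, then $M(\Phi,\tau)\le C(A)\log\log N$ for some permutation $\tau$.
\end{Theorem}

A recent preprint of Lewko \cite{L} answers the questions of Kolmogorov and Garsia in the negative by means of uniformly bounded systems. (We cite it from memory, and nothing below depends on it.) By Theorem \ref{Bo}, such examples cannot give growth faster than $\log\log N$. To our knowledge, no upper bound for $G(N)$ better than $\log N$, and no lower bound better than $\log\log N$, was known. This leaves the following problem.

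{\bf The rearrangement problem for general systems.} Does Theorem \ref{Bo} hold without the assumption of uniform boundedness? Can Theorem \ref{MR} be improved at all by a rearrangement, that is, is $G(N)=o(\log N)$?

We answer both questions. The answer to the second is positive.

\begin{Theorem}\label{UT}
Let $\Phi$ be any orthonormal system of $N\ge16$ functions. With probability at least $1-1/N$, a uniformly random permutation $\tau$ satisfies
$$M(\Phi,\tau)\le C(\log N)^{1/2}\log\log N.$$
\end{Theorem}

\begin{Corollary}\label{UC}
For every orthonormal system $\{\ff_n\}_{n=1}^\infty$ there is a permutation $\tau$ of $\mathbb N$, preserving each block $[2^s,2^{s+1})$, such that $\sum a_{\tau(n)}\ff_{\tau(n)}$ converges almost everywhere whenever
$$\sum_{n\ge16}a_n^2\,\log n\,(\log\log n)^2<\infty.$$
\end{Corollary}

The answer to the first question is negative.

\begin{Theorem}\label{LT}
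For every $N\ge2$ there is an orthonormal system $\Phi$ of $N$ step functions on $[0,1]$ such that every permutation $\tau$ satisfies
$$M(\Phi,\tau)\ge c(\log N)^{1/10}.$$
\end{Theorem}

In particular, $G(N)$ lies between two powers of $\log N$ with exponents in $(0,1)$. We do not determine the exact exponent.

The proof of Theorem \ref{UT} follows the scheme used by Dai and Temlyakov \cite{DT} for universal sampling discretization. Greedy approximation in a smooth space, with a logarithmically large exponent in place of $\infty$, gives entropy bounds in the uniform norm. The level sets of the approximants are then few enough for a union bound over a random sample. Here the sample consists of indices of the system rather than points of $\Omega$. The large exponent is applied to the index of the partial sum, so no bound on $\|\ff_j\|_\infty$ is needed.

Section \ref{X} contains the greedy algorithm and a general theorem on random subsystems. In Section \ref{Y} we deduce Theorem \ref{UT} and Corollary \ref{UC}. Section \ref{Z} begins with a simple example on which random permutations fail, and then constructs the system for Theorem \ref{LT}. That theorem is proved in Section \ref{W}. Section \ref{R} contains some remarks.

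The letters $C$ and $c$ in estimates stand for positive absolute constants, and $\log$ is the natural logarithm. We write $|A|$ for the cardinality of a finite set and $|I|$ for the length of an interval.

\section{Some general entropy bounds and random subsystems}\label{X}

Let $\gamma\ge1$. We call a real Banach space $X$ {\it $\gamma$-smooth} if there is a map $J:X\to X^*$ such that
\begin{equation}\label{sm}
\|x+y\|^2\le\|x\|^2+2\ip{Jx}{y}+\gamma\|y\|^2,\qquad x,y\in X.
\end{equation}
For $2\le p<\infty$ the space $\ell_p^d$ is $(p-1)$-smooth, with $J$ the gradient of $\frac12\|\cdot\|_p^2$. Indeed, by H\"older's inequality the second derivative of $\frac12\|x+ty\|_p^2$ in $t$ is at most $(p-1)\|y\|_p^2$. Integrating \eqref{sm}, we see that $L_2(\mu;\ell_p^d)$ is also $(p-1)$-smooth.

Throughout this section $X$ is $\gamma$-smooth, $N\ge2$, and $x_1,\dots,x_N$ lie in the unit ball of $X$. Put $n:=\lceil\log_4N\rceil$. For $m\ge0$ let $\cA_m$ be the set of all sums
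$$\sum_{i=1}^m\pm\gamma^{-1}2^{-l_i}x_{j_i},\qquad 1\le l_i\le n,\quad 1\le j_i\le N.$$
Then $|\cA_m|\le(2nN)^m\le N^{3m}$.

\begin{Lemma}\label{greedy}
For every $w\in X^*$ with $\|w\|\le1$ there are integers $m_l\ge0$ and elements $z_l\in\cA_{m_l}$, $1\le l\le n$, such that
$$\max_{j\le N}|\ip{w-Jz_l}{x_j}|\le2^{-l},\qquad\sum_{l=1}^n4^{-l}m_l\le2\gamma.$$
\end{Lemma}

\begin{proof}
Let $Q(z):=\|z\|^2-2\ip wz$, so that $Q\ge-1$ and $Q(0)=0$. Start from $z=0$ and run stages $l=1,\dots,n$. At stage $l$, as long as some $j$ satisfies $|\ip{w-Jz}{x_j}|>2^{-l}$, add $\pm\gamma^{-1}2^{-l}x_j$ to $z$, with the sign of $\ip{w-Jz}{x_j}$. By \eqref{sm}, this step decreases $Q$ by at least
$$2\gamma^{-1}4^{-l}-\gamma^{-1}4^{-l}=\gamma^{-1}4^{-l}.$$
Hence stage $l$ ends after a finite number $k_l$ of steps, and $\sum_l4^{-l}k_l\le\gamma$. Let $z_l$ be the value of $z$ at the end of stage $l$, and let $m_l:=k_1+\dots+k_l$. Then $\sum_l4^{-l}m_l\le\frac43\gamma$.
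\end{proof}

The lemma bounds the entropy of the set $\{(\ip w{x_j})_j:\|w\|\le1\}$ in $\ell_\infty^N$, with one budget shared by all scales. The algorithm is a form of the $p$-norm perceptron \cite{GLS}. An entropic descent was recently used in \cite{BIK} to remove a logarithm from bounds on restricted isometries.

The next theorem is a variant of selection theorems of Talagrand \cite{T1,T2}, which grew out of \cite{B2}. We give a direct proof with the dependence on the parameters that we need.

\begin{Theorem}\label{sel}
Assume that $\|\sum a_jx_j\|^2\le B^2\sum a_j^2$ for all real $a_j$. Let $0<\delta\le1/2$, and let $\Lambda$ contain each $j\le N$ independently with probability $\delta$. With probability at least $1-N^{-5}$ we have, for all real $a_j$,
$$
\Bigl\|\sum_{j\in\Lambda}a_jx_j\Bigr\|^2\le C\Bigl(1+\frac{\sqrt\delta\,B^2+\gamma\log N}{\log(1/\delta)}\Bigr)\sum_{j\in\Lambda}a_j^2.
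$$
\end{Theorem}

\begin{proof}
Define the level sets $D_l(z):=\{j:|\ip{Jz}{x_j}|>2^{1-l}\}$. For a fixed set $D$,
$$\E\,\delta^{-|D\cap\Lambda|/2}=(1-\delta+\sqrt\delta)^{|D|}\le e^{\sqrt\delta|D|}.$$
By Markov's inequality and a union bound, the inequalities
\begin{equation}\label{ub}
\tfrac12\log(1/\delta)\,|D_l(z)\cap\Lambda|\le\sqrt\delta\,|D_l(z)|+(4m+7)\log N
\end{equation}
hold for all $l\le n$, $m\ge0$ and $z\in\cA_m$, except with probability at most $n\sum_{m\ge0}N^{-m-7}\le N^{-5}$. Suppose that they hold.

Let $\|w\|\le1$ and $v_j:=\ip w{x_j}$. Then $|v_j|\le1$ and $\sum v_j^2\le B^2$. Take $z_l$ from Lemma \ref{greedy} and write $D_l:=D_l(z_l)$. We have
$$\{j:|v_j|>3\cdot2^{-l}\}\subset D_l\subset\{j:|v_j|>2^{-l}\}.$$
The second inclusion gives $\sum_l4^{-l}|D_l|\le\frac43B^2$. If $|v_j|>3\cdot2^{-n}$, then $3\cdot2^{-l}<|v_j|\le6\cdot2^{-l}$ for some $1\le l\le n$. The first inclusion and \eqref{ub} therefore give
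\begin{align*}
\sum_{j\in\Lambda}v_j^2&\le9N4^{-n}+36\sum_{l=1}^n4^{-l}|D_l\cap\Lambda|\\
&\le9+\frac{72}{\log(1/\delta)}\Bigl(\frac43\sqrt\delta\,B^2+(8\gamma+3)\log N\Bigr).
\end{align*}
The theorem follows by duality.
\end{proof}

\section{Proof of Theorem \ref{UT}}\label{Y}

Let $t_1,\dots,t_N$ be independent and uniform in $[0,1)$, and order the functions by increasing $t_j$. This is a uniformly random order. Let $\kappa$ be the least power of two with $2^\kappa\ge N^3$, and let $k$ run over $2,4,8,\dots,\kappa/2$.

First, fix $k$. For a dyadic interval $I$ of length $2^{-k}$ put $\Lambda_I:=\{j:t_j\in I\}$. Let $r_j\in\{0,\dots,2^k-1\}$ be the integer formed by the binary digits of $t_j$ in places $k+1,\dots,2k$. The sets $\Lambda_I$ are independent of the $r_j$. We condition on the $r_j$ and set
$$X:=L_2(\mu;\ell_k^{2^k}),\qquad x_j:=\tfrac12\ff_j\cdot\bigl(\mathbf 1_{\{r_j<r\}}\bigr)_{0\le r<2^k}.$$
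The space $X$ is $k$-smooth. In dimension $2^k$ we have $\|y\|_\infty\le\|y\|_k\le2\|y\|_\infty$, so $\|x_j\|\le1$. Theorem \ref{MR}, applied to the $2^k$ orthogonal functions $\sum_{r_j=r}a_j\ff_j$, shows that we may take $B=Ck$.

Apply Theorem \ref{sel} with $\delta=2^{-k}$. The smoothness constant $k$ cancels against $\log(1/\delta)$. With probability at least $1-N^{-5}$, for all coefficients, the function
$$M_I:=\max_{0\le r<2^k}\Bigl|\sum_{j\in\Lambda_I,\ r_j<r}a_j\ff_j\Bigr|$$
satisfies
\begin{equation}\label{MI}
\|M_I\|_2^2\le C\log N\sum_{j\in\Lambda_I}a_j^2.
\end{equation}
There are at most $2N^3$ pairs $(k,I)$. The probability that two of the $t_j$ share their first $\kappa$ digits is at most $1/(2N)$. So with probability at least $1-1/N$ no two of them do, and \eqref{MI} holds for all $k$ and $I$.

Second, assume that this event occurs and that $\sum a_j^2\le1$. Every partial sum has the form $F(t):=\sum_{t_j<t}a_j\ff_j$ with $t\in2^{-\kappa}\mathbb Z\cap[0,1]$. Writing $[t]_k:=2^{-k}\lfloor2^kt\rfloor$, we have
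$$F(t)=F([t]_2)+\sum_k\bigl(F([t]_{2k})-F([t]_k)\bigr).$$
Consequently,
$$\max_t|F(t)|\le\max_{1\le i\le4}|F(i/4)|+\sum_k\Bigl(\sum_{|I|=2^{-k}}M_I^2\Bigr)^{1/2}.$$
The first term has $L_2$ norm at most $2$. By \eqref{MI}, each term of the sum over $k$ has norm at most $C\sqrt{\log N}$. There are at most $C\log\log N$ such terms, and the theorem is proved. \qed

\begin{proof}[Proof of Corollary \ref{UC}]
Order each block $[2^s,2^{s+1})$, $s\ge4$, by Theorem \ref{UT}. Let $f_s$ be the sum of the series over this block, and let $f_s^*$ be the maximal partial sum within it. By assumption, $\sum_ss(\log s)^2\|f_s\|_2^2<\infty$. The Cauchy--Schwarz inequality gives $\sum\|f_s\|_2<\infty$, so $\sum f_s$ converges almost everywhere. Also $\sum\|f_s^*\|_2^2<\infty$, so $f_s^*\to0$ almost everywhere.
\end{proof}

\section{A step from random to arbitrary permutations}\label{Z}

For a dyadic interval $I\subset[0,1)$, let $t(I)$ be its midpoint, $I^-$ its left half and $I^+$ its right half. It is classical that ordering the Haar functions by midpoints produces large partial sums (see \cite{KS,O}). The following example finds this configuration inside a random order.

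\begin{Proposition}\label{rand}
For every $k\ge1$ there is an orthonormal system $\Phi$ of at most $2^{Ck^2}$ functions such that a uniformly random $\tau$ satisfies $M(\Phi,\tau)\ge\sqrt k/3$ with probability at least $1/2$.
\end{Proposition}

\begin{proof}
Let $R:=4^{k+1}$. Take a rooted tree in which each vertex $\nu$ of depth less than $k$ has children $(\nu,r,\pm)$, $1\le r\le R$. Let $\epsilon_{\nu,r}$ be independent random signs on $\Omega$. Attach the event $\Omega$ to the root, and put
$$E_{(\nu,r,\pm)}:=E_\nu\cap\{\epsilon_{\nu,r}=\pm1\}.$$
The functions $\mu(E_\nu)^{-1/2}\mathbf 1_{E_\nu}\epsilon_{\nu,r}$ are orthonormal, and there are at most $(2R)^k$ of them. Order them by independent uniform labels in $[0,1)$.

Assign the interval $[0,1)$ to the root. If a vertex $\nu$ of depth less than $k$ has been assigned $I$, choose $r$ so that the label of $(\nu,r)$ is within $2^{-k-2}$ of $t(I)$, and assign $I^\pm$ to $(\nu,r,\pm)$. The procedure fails with probability at most $2^k\exp(-2^{-k-1}R)\le1/2$.

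The sum of the chosen functions $\mathbf 1_{E_\nu}\epsilon_{\nu,r}$ has norm $\sqrt k$. At each point exactly $k$ of them are nonzero. Among these, a positive term precedes all deeper terms and a negative term follows them. So all positive terms come first. If there are $s$ of them, the maximal partial sum is at least $\max(s,k-2s)\ge k/3$.
\end{proof}

This system is a martingale difference sequence when ordered by depth, so it does have a good order. To exclude all orders, we give the index set a metric in which every large subset is close to most points. Nearby indices will play the role of the $R$ candidates above.

Fix $k\ge1$ and put
$$K:=16k,\qquad L:=2^{19}k,\qquad q:=2^L,\qquad m:=5LK,\qquad P:=q^{3mL}.$$

{\bf The index set.} Let $V$ consist of all triples $v=(Z,W,\ell)$, where
\begin{itemize}
\item $Z$ is an $m\times m$ matrix over the field $\F_q$;
\item $W=(W_1\subset\dots\subset W_L)$ is a flag of subspaces of $\F_q^m$ with $\dim W_i=i-1$;
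\item $\ell=(\ell_1,\dots,\ell_L)\in\{0,\dots,K-1\}^L$.
\end{itemize}
There are at most $q^{mL}$ flags, and $K\le q$. Hence
\begin{equation}\label{size}
\log|V|\le(m^2+mL+L)\log q\le Ck^5.
\end{equation}
For $1\le i\le L$ define
$$\pi_i(v):=(Z\bmod W_i,\ W_i,\ \ell_i),\qquad\Gamma_i:=\pi_i(V),$$
where each column of $Z$ is reduced modulo $W_i$. We call $\ell_i$ the {\it level} of $\pi_i(v)$. Each fibre of $\pi_i$ has at most $R:=q^{(2m+1)L}$ elements. We use the metric
$$\rho(v,v'):=|\{i:\pi_i(v)\ne\pi_i(v')\}|.$$

The use of flags and the near independence in the next proof are borrowed from the theory of high-dimensional expanders \cite{DK,KO,DH}.

\begin{Lemma}\label{conc}
Let $B\subset V$ and $|B|\ge2^{-k-1}|V|$. For $v$ uniform in $V$,
$$\PP\{\rho(v,B)>L/16\}\le2^{-k-4}.$$
\end{Lemma}

\begin{proof}
Put $F:=\rho(\cdot,B)$. Let $\E_i$ be the conditional expectation given $\pi_1,\dots,\pi_i$. Thus $\E_0=\E$, and $\E_L$ is the identity. Let $F_i$ be the conditional expectation of $F$ given all $\pi_s$ with $s\ne i$. Since $F$ is $1$-Lipschitz, $|F-F_i|\le1$. We claim that
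\begin{equation}\label{near}
\|(\E_i-\E_{i-1})F_i\|_2^2\le q^{-1}\|F_i\|_2^2\le L^2/q.
\end{equation}
For $i=L$ the left side is zero.

Let $1<i<L$, and fix $\pi_1,\dots,\pi_{i-1}$. This fixes $Z$ and $W_{i-1}$, and $F_i$ becomes a function of $(W_s,\ell_s)_{s>i}$. Given $W_{i+1}$, these variables are independent of $(W_i,\ell_i)$. Hence $\E_iF_i$ is obtained by conditioning first on $W_{i+1}$ and then on $W_i$. In the projective space of $\F_q^m/W_{i-1}$, the pair $(W_i,W_{i+1})$ is a uniformly random incident point and line.

Let $T$ be the averaging operator from functions on lines to functions on points. The Markov operator $TT^*$ stays at a point with probability $1/(q+1)$, and otherwise moves to a uniformly chosen other point. Its eigenvalue on functions of mean zero is therefore at most $1/(q+1)$. This proves \eqref{near} for such $i$.

Let $i=1$. For fixed $(W,\ell)$, the function $F_1$ depends only on $Z\bmod W_2$. Its Fourier coefficient at an additive character $\chi$ of the space of matrices thus vanishes unless $\chi$ is trivial on all matrices with columns in $W_2$. For $\chi\ne1$ this forces $W_2$ to lie in a fixed hyperplane, which has probability at most $1/q$. By the Cauchy--Schwarz inequality,
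$$|\E_{W,\ell}\widehat{F_1}(\chi)|^2\le q^{-1}\E_{W,\ell}|\widehat{F_1}(\chi)|^2,\qquad\chi\ne1.$$
As $F_1$ does not depend on $\ell_1$, we have $\E_1F_1=\E_{W,\ell}F_1$. Summing over $\chi$ gives \eqref{near}.

Now write
$$F-\E F=\sum_{i=1}^L(\E_i-\E_{i-1})(F-F_i)+\sum_{i=1}^L(\E_i-\E_{i-1})F_i.$$
The first sum has martingale differences bounded by $2$. The terms of the second are orthogonal, so its second moment is at most $L^3/q$. The inequalities of Azuma and Chebyshev, each applied with threshold $L/64$, give
$$\PP\{|F-\E F|\ge L/32\}\le2e^{-16k}+2^{12}L/q\le2^{-k-4}.$$
Since $\PP\{F=0\}\ge2^{-k-1}$, we must have $\E F<L/32$. The lemma follows.
\end{proof}

{\bf The shifts.} At most $q^{(m+5L)L}\le q^{2mL}$ of the $q^{5mL}$ matrices of size $m\times5L$ have rank less than $L$. So we can choose, one after another, $P$ such matrices whose pairwise differences have rank at least $L$. Denote this set by $\cC$ and call its elements {\it letters}.

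Write $Z=(Z^1,\dots,Z^K)$ in blocks of $5L$ columns. For $c\in\cC$ put
$$\sigma_c(Z,W,\ell):=\bigl((Z^K+c,Z^1,\dots,Z^{K-1}),\ W,\ \ell+1\bigr),$$
where $1$ is added to each $\ell_i$ modulo $K$. This is a permutation of $V$. It induces a permutation of each $\Gamma_i$, which we also denote by $\sigma_c$. For a word $\bc=c_1\dots c_n$ put $\sigma_\bc:=\sigma_{c_n}\cdots\sigma_{c_1}$.

\begin{Lemma}\label{free}
If $\bc\ne\bc'$ are words of length less than $K$, then $\sigma_\bc y\ne\sigma_{\bc'}y$ for all $i$ and $y\in\Gamma_i$. Equivalently, $\rho(\sigma_\bc v,\sigma_{\bc'}v)=L$ for all $v\in V$.
\end{Lemma}

\begin{proof}
Words of different lengths give different levels. A word of length $n$ shifts the blocks cyclically $n$ times and adds $(c_n,\dots,c_1,0,\dots,0)$. For two distinct words of length $n$, the resulting matrices differ by a matrix of rank at least $L>\dim W_i$. Hence they differ modulo $W_i$.
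\end{proof}

{\bf The functions.} Fix a set $\cD\subset\cC$ of $LR+1$ letters. Since $16k(LR+1)\le qR\le P$, we have
\begin{equation}\label{few}
|\cD|/P\le1/(16k).
\end{equation}
Fix $c_0\in\cD$. Each $v$ shares a fibre of some $\pi_i$ with fewer than $LR$ other points. Greedy colouring therefore gives a map $\xi:V\to\cD\setminus\{c_0\}$ such that
\begin{equation}\label{inj}
v\mapsto(\pi_i(v),\xi(v))\quad\text{is injective for each }i.
\end{equation}
Since $P$ is a power of two, there is a matrix $(H(b,c))_{b,c\in\cC}$ with entries $\pm1$ and orthogonal rows.

Let $\Omega_i$ be the set of pairs $(y,c)\in\Gamma_i\times\cC$ such that $c\in\cD$ or $y$ has level $K-1$. We give it the counting measure. For $y\in\Gamma_i$ and $b,c\in\cC$, define functions on $\Omega_i$ by downward induction on the level of $y$:
\begin{equation}\label{wp}
e_{y,c}:=\begin{cases}\mathbf 1_{\{(y,c)\}},&(y,c)\in\Omega_i,\\ u_{\sigma_cy,\,c},&\text{otherwise,}\end{cases}
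\qquad u_{y,b}:=P^{-1/2}\sum_{c\in\cC}H(b,c)e_{y,c}.
\end{equation}
This is the recursion of the fast Walsh transform, with a small proportion of the wave packets set aside at each level.

\begin{Lemma}\label{on}
The functions $u_{y,b}$, $y\in\Gamma_i$, $b\in\cD$, are orthonormal in $\ell_2(\Omega_i)$.
\end{Lemma}

\begin{proof}
Let $\mathcal U_s$ consist of all $u_{y,b}$ with $y$ of level $s$, together with those with $y$ of level greater than $s$ and $b\in\cD$. We show by downward induction that $\mathcal U_s$ is orthonormal and supported on pairs of level at least $s$, starting from $\mathcal U_K=\emptyset$.

Adjoin to $\mathcal U_{s+1}$ the indicators of the points of $\Omega_i$ of level $s$. The family remains orthonormal. Since each $\sigma_c$ is injective, the $e_{y,c}$ of level $s$ are distinct members of this family, and the remaining members are the $u_{y,b}$ of higher level with $b\in\cD$. Applying the orthogonal matrix $P^{-1/2}H$ for each $y$ of level $s$ gives $\mathcal U_s$. The case $s=0$ proves the lemma.
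\end{proof}

Let $\Omega$ be the disjoint union of $\Omega_1,\dots,\Omega_L$. For $v\in V$ define
\begin{equation}\label{sys}
\ff_v:=L^{-1/2}u_{\pi_i(v),\,\xi(v)}\quad\text{on }\Omega_i,\qquad 1\le i\le L.
\end{equation}
By \eqref{inj} and Lemma \ref{on}, these functions are orthonormal in $\ell_2(\Omega)$.

\section{Proof of Theorem \ref{LT}}\label{W}

We show that the system \eqref{sys} satisfies $M(\Phi,\tau)\ge\sqrt k/4$ for every $\tau$. This suffices. Adjoining functions supported off $\Omega$ does not decrease $\min_\tau M(\Phi,\tau)$. Replacing points by intervals of equal length and normalizing does not change it. By \eqref{size}, for large $N$ we may take $k\ge c(\log N)^{1/5}$. For the remaining $N$ we use $M\ge1$.

Fix an order on $V$. Cut it into $2^k-1$ consecutive blocks, each with at least $2^{-k-1}|V|$ elements. Label the blocks $B_I$ by the dyadic intervals of length greater than $2^{-k}$, in increasing order of $t(I)$.

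{\bf The coefficients.} A {\it node} is a word of length less than $k$ with all letters outside $\cD$. A {\it leaf} is a word $\bc c$ which is not a node, where $\bc$ is a node. Denote the last letter of $\bc$ by $\bar\bc$, with $\bar\emptyset:=c_0$.

Fix $v\in V$, to be chosen later. Put $I(\emptyset):=[0,1)$ and $\beta(\emptyset):=1$. Suppose that $I(\bc)$ and $\beta(\bc)$ are defined for a node $\bc$. Let $j(\bc)$ be a point of $B_{I(\bc)}$ nearest to $\sigma_\bc v$, and let $\xi_\bc:=\xi(j(\bc))$. For $c\in\cC$ set
\begin{gather*}
\epsilon(\bc,c):=H(\xi_\bc,c)H(\bar\bc,c),\qquad I(\bc c):=I(\bc)^{\epsilon(\bc,c)},\\
\beta(\bc c):=P^{-1/2}H(\bar\bc,c)\beta(\bc).
\end{gather*}
By \eqref{few},
\begin{equation}\label{mass}
\frac{15k}{16}\le\sum_{\bc\text{ node}}\beta(\bc)^2=\sum_{n=0}^{k-1}\Bigl(1-\frac{|\cD|}P\Bigr)^n\le k.
\end{equation}
Call a node {\it good} if $\rho(\sigma_\bc v,j(\bc))\le L/16$. By Lemma \ref{free}, distinct good nodes have distinct indices $j(\bc)$. Put
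$$f:=\sum_{\bc\text{ good}}\beta(\bc)\ff_{j(\bc)},\qquad S:=\|f\|_2^2=\sum_{\bc\text{ good}}\beta(\bc)^2\le k.$$
Let $f^*$ be the maximal partial sum of $f$ in the given order. It remains to find $v$ with $\|f^*\|_2\ge k/4$.

{\bf The test functions.} Call $i$ {\it admissible} if $\pi_i(v)$ has level at most $K-1-k$. Fix such an $i$. For nodes $\bc$ put $y_\bc:=\pi_i(\sigma_\bc v)$, and define on $\Omega_i$
$$g_\emptyset:=u_{y_\emptyset,c_0},\qquad g_{\bc c}:=\beta(\bc c)e_{y_\bc,c},\qquad h_\bc:=\beta(\bc)u_{y_\bc,\xi_\bc}.$$
All the $y_\bc$ have level at most $K-2$. So \eqref{wp} gives $g_\bc=\beta(\bc)u_{y_\bc,\bar\bc}$ for every node $\bc$, and then
\begin{equation}\label{split}
g_\bc=\sum_{c\in\cC}g_{\bc c},\qquad h_\bc=\sum_{c\in\cC}\epsilon(\bc,c)g_{\bc c}.
\end{equation}
In particular, $g_\emptyset$ is the sum of the $g_\bc$ over all leaves.

These summands have disjoint supports. Indeed, by \eqref{wp}, for a leaf $\bc$ every point of the support of $g_\bc$ has the form $(\sigma_{\mathbf w}y_\emptyset,c)$, where $\mathbf w$ has length less than $K$ and the word $\mathbf wc$ begins with $\bc$. By Lemma \ref{free} the point determines $\mathbf wc$, and no leaf is an initial segment of another.

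For $t\in[0,1]$ and a dyadic interval $I$ put
$$\theta_t(I):=\frac{|I\cap(t,1)|}{|I|},\qquad\Delta_t(I):=\frac{\theta_t(I^+)-\theta_t(I^-)}2.$$
Then $\theta_t(I^\pm)=\theta_t(I)\pm\Delta_t(I)$, $0\le\Delta_t(I)\le\frac12$, and $\Delta_{t(I)}(I)=\frac12$. By \eqref{split}, for each node $\bc$,
$$\sum_{c\in\cC}\theta_t(I(\bc c))g_{\bc c}=\theta_t(I(\bc))g_\bc+\Delta_t(I(\bc))h_\bc.$$
Summing over the nodes, we obtain
\begin{equation}\label{tel}
g^t:=\sum_{\bc\text{ leaf}}\theta_t(I(\bc))g_\bc=(1-t)g_\emptyset+\sum_{\bc\text{ node}}\Delta_t(I(\bc))h_\bc.
\end{equation}

Let $\psi_\bc:=u_{\pi_i(j(\bc)),\,\xi_\bc}$, which is the restriction of $\sqrt L\,\ff_{j(\bc)}$ to $\Omega_i$. We estimate in two ways the sum
$$\Sigma_i:=\sum_{\bc\text{ good}}\beta(\bc)\ip{\psi_\bc}{g^{t(I(\bc))}}.$$

For the upper bound we use the first expression in \eqref{tel}. At each point, $g^t$ equals $g_\emptyset$ times a nonincreasing function of $t$ with values in $[0,1]$. Since $j(\bc)\in B_{I(\bc)}$ and the blocks are ordered by midpoints, summation by parts gives
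\begin{equation}\label{up}
\Sigma_i\le\sqrt L\,\ip{f^*}{|g_\emptyset|}\le\sqrt L\,\|f^*\|_{\ell_2(\Omega_i)}.
\end{equation}

For the lower bound we use the second expression and Lemma \ref{on}. Since $\xi_\bc\ne c_0$, we have $\ip{\psi_\bc}{g_\emptyset}=0$. Also $\ip{\psi_\bc}{h_{\bc'}}=\beta(\bc')$ if
\begin{equation}\label{match}
(\pi_i(j(\bc)),\xi_\bc)=(y_{\bc'},\xi_{\bc'}),
\end{equation}
and this inner product is zero otherwise. For each $\bc$, at most one node $\bc'$ satisfies \eqref{match}, by Lemma \ref{free}. For each $\bc'$, at most one good node $\bc$ satisfies it, by \eqref{inj}.

If $\pi_i(j(\bc))=y_\bc$, then $\bc'=\bc$, and $\bc$ contributes $\beta(\bc)^2/2$ to $\Sigma_i$. Let $U_i$ be the sum of $\beta(\bc)^2$ over the good nodes with $\pi_i(j(\bc))\ne\pi_i(\sigma_\bc v)$. By the Cauchy--Schwarz inequality and \eqref{mass}, these nodes contribute at most $\frac12\sqrt{kU_i}$ in absolute value. Hence
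\begin{equation}\label{low}
\Sigma_i\ge\tfrac12\bigl(S-U_i-\sqrt{kU_i}\bigr).
\end{equation}

{\bf The choice of $v$.} The definition of $U_i$ makes sense for every $i$. By the definition of a good node, $L^{-1}\sum_{i=1}^LU_i\le k/16$, and so $L^{-1}\sum_{i=1}^L\sqrt{kU_i}\le k/4$. Let $\alpha$ be the proportion of indices $i$ that are not admissible. From \eqref{up} and \eqref{low},
\begin{equation}\label{fin}
\|f^*\|_2\ge L^{-1/2}\sum_{i\text{ admissible}}\|f^*\|_{\ell_2(\Omega_i)}\ge\frac12\Bigl(S-\alpha k-\frac k{16}-\frac k4\Bigr).
\end{equation}

Finally, let $v$ be uniform in $V$. Then $\E\alpha=k/K=1/16$. For each node $\bc$, the point $\sigma_\bc v$ is also uniform. By Lemma \ref{conc}, with probability at least $15/16$ it is within distance $L/16$ of all the blocks $B_I$, and in that case $\bc$ is good. The numbers $\beta(\bc)$ do not depend on $v$, so \eqref{mass} gives $\E S\ge(15/16)^2k\ge7k/8$. The right side of \eqref{fin} therefore has expectation at least $k/4$. Thus $\|f^*\|_2\ge k/4$ for some $v$, as required. \qed

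\section{Concluding remarks}\label{R}

\begin{enumerate}
\item In Section \ref{Y}, orthonormality was used only through Theorem \ref{MR} and the inequality $\|\sum a_j\ff_j\|_2^2\le\sum a_j^2$. The usual dyadic proof of Theorem \ref{MR} needs only this inequality. Hence Theorem \ref{UT} holds for every system that satisfies it.

\item The exact order of $G(N)$ remains open. By Proposition \ref{rand}, a uniformly random permutation cannot give an exponent below $1/4$ in Theorem \ref{UT}. We have not tried to optimize the exponent $1/10$ in Theorem \ref{LT}.

\item Theorem \ref{LT} concerns the $L_2$ norm of the maximal partial sum, as does Garsia's conjecture. The test functions in Section \ref{W} have very different heights on different sets $\Omega_i$, and the proof does not give the same lower bound for the weak type $(2,2)$ norm. We do not know whether Theorem \ref{Bo} extends to general systems in that weaker form.
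\end{enumerate}

\end{document}
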